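\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{\sc Theorem}
\newtheorem{cor}{\sc Corollary}
\newtheorem{lem}{\sc Lemma}
\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}
\def\K{{\mathcal K}}\def\P{{\mathcal P}}\def\T{{\mathcal T}}
\def\Y{{\mathcal Y}}\def\O{{\mathcal O}}
\def\f{\mathfrak{f}}\def\p{\mathfrak{p}}\def\q{\mathfrak{q}}
\def\ord{\operatorname{ord}}\def\Nb{\overline N}
\def\proof{\noindent{\sc Proof.~}}
\def\remark{\noindent{\sc Remark.~}}
\def\Ende{\quad{\sf q.e.d.}\medskip}
\title{A Second Main Theorem For Differential Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\begin{quote}{\sc Abstract.} We extend Nevanlinna's Second Main
Theorem from values to arbitrary algebraic conditions on
$f,f',\dots,f^{(k)}$ and to arbitrary algebraic differential equations,
both with small coefficients. Multiplicities are truncated at level one,
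and the constant is $2+\epsilon$, whatever the orders and degrees. The
inequality holds unless $f$ solves one differential equation determined by
the targets and $\epsilon$. It yields inequalities of Hayman and Gol'dberg
type for non-linear differential polynomials. It also shows that a function
with $m(r,f)=S(r,f)$ and simple poles solves a differential equation as
soon as its Laurent coefficients obey three independent algebraic
relations. For recurrent limit functions of generalised Yosida functions we
bound the order of this equation explicitly.\end{quote}

\medskip\noindent{\sc Keywords.} Second Main Theorem, differential
polynomial, small function, algebraic differential equation, Yosida
function, re-scaling

\medskip\noindent{\sc 2020 MSC.} 30D35, 30D45, 34M05, 12H05}

\section{Introduction}\label{S1}

\noindent{\sc Values and small functions.} Nevanlinna's Second Main Theorem
bounds the total proximity and ramification of a meromorphic function $f$
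over finitely many values by $2T(r,f)+S(r,f)$. Osgood~\cite{Os} and
Steinmetz~\cite{St86} replaced the values by small functions in the
proximity part, and Yamanoi~\cite{Y04} in the whole theorem.
Yamanoi~\cite{Y13} also proved Gol'dberg's conjecture,
$(k-1)\Nb(r,f)\le N(r,1/f^{(k)})+\epsilon T(r,f)$ for most $r$.

\medskip\noindent{\sc Differential polynomials.} Non-linear expressions in
$f$ and its derivatives have been studied since Hayman's paper~\cite{H59};
see for instance \cite{St81,HW}. The results concern expressions of special
shape, typically monomials or sums with a dominating power of $f$. Yet
Painlev\'e's equations, and the relations between the Laurent coefficients
of their solutions, lead to conditions on $f,f',f'',\dots$ of a quite
general kind. Motivated by these equations, Steinmetz~\cite{StY} introduced
the generalised Yosida classes, and determined in them the distribution of
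the $c$-points and the critical points. We ask how often, and how closely, a
meromorphic function can satisfy an {\it arbitrary} algebraic condition on
its derivatives.

\medskip\noindent{\sc Counting constants.} A rational function of degree $n$
has about $2n$ parameters; the corresponding statement for functions with
bounded spherical derivative is Tsukamoto's theorem~\cite{Ts}. To impose $c$
independent equations at a point that is free to move uses up $c-1$
parameters. We shall prove that this count is an upper bound: a function
which exceeds it solves an algebraic differential equation.

\medskip\noindent{\sc Definition.} We use the notation of \cite{H64};
$S(r,f)$ stands for $o(T(r,f))$ outside a set of finite measure. Let
$\K\supset\C$ be a field of meromorphic functions in the plane, closed under
differentiation. A transcendental meromorphic function $f$ is {\it
admissible} if $T(r,a)=S(r,f)$ for every $a\in\K$.

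The ring $\K\{y\}=\K[y_0,y_1,\dots]$ of differential polynomials has the
derivation $D$ with $Dy_i=y_{i+1}$ ($y_0=y$), and the partial derivatives
$\partial_i=\partial/\partial y_i$. Its field of fractions
$\K\langle y\rangle$ contains a second such ring $\K\{\tilde y\}$, with
$\tilde y=1/y$. Substituting $f$ for $y$ in $P$ gives $P[f]$. If
$P\notin\K$ has order $k$, then $\hat P=\partial_kP$ is its {\it separant}.

A {\it condition of codimension} $c$ is a finite subset of
$\K[y_0,\dots,y_k]$, $1\le c\le k+1$, whose common zeros over the algebraic
closure $\overline\K$ form a (possibly empty) set of dimension at most
$k+1-c$. The function $f$ {\it meets} it at $z$ if $f(z)\ne\infty$ and
$G[f](z)=0$ for each of its members $G$. Conditions on $\tilde y$ are
defined in the same way and refer to $1/f$.

Our {\it targets} are finitely many conditions on $y$ or $\tilde y$, and a
finite non-empty set $\P\subset\K\{y\}\setminus\K$. Let $c(z)$ be the
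largest codimension of a condition met at $z$, and $p(z)$ the multiplicity
of $z$ as a pole of $f$ (each is $0$ if there is none). We set
\begin{gather*}
\phi=(1+|f|^2)\max_{P\in\P}\max_i\Big|\frac{\partial_iP[f]}{P[f]}\Big|,
\qquad
\nu(z)=2p(z)+\max_{P\in\P}\ord_z\frac{P[f]}{\hat P[f]},\\
\kappa(z)=\max\{1,c(z),\nu(z)\}-1 .
\end{gather*}
Thus $1/\phi$ is the chordal distance from $f$ to the equations $P=0$, as
estimated by one step of Newton's method, and $\nu$ is an order of contact.
By $N(r,\kappa)$ we denote the integrated counting function in which $z$
counts $\kappa(z)$ times. The main result, Theorem~\ref{SMT}, is the
inequality
\begin{equation}\label{main}
m(r,\phi)+N(r,\kappa)\le(2+\epsilon)T(r,f)+S(r,f).
\end{equation}
It holds for every admissible $f$ that does not solve a certain equation
$\Omega=0$, which depends only on the targets and on $\epsilon$.

\medskip\noindent{\sc Remarks and Examples.}
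\begin{itemize}
\item For $\P=\{y-a_1,\dots,y-a_q\}$, (\ref{main}) gives the inequality of
\cite{Y04}. The constant $2$ cannot be lowered: take $\P=\{y\}$ and $f=e^g$.
\item Exceptions cannot be avoided, even if $P[f]\not\equiv0$. For $f=e^z$
and $P=y_1-y_0+y_0^n$ we have $m(r,\phi)\ge nT(r,f)$. Our equation
$\Omega=0$ has high order, and we do not determine the true exceptions. In
particular, Yamanoi's theorems, which have none, are recovered only for
functions with $\Omega[f]\not\equiv0$. An explicit bound for the order is
obtained in the Yosida classes (Theorem~\ref{YOS}).
\item The closest work known to me is the recent sharp Second Main Theorem
for entire curves on surfaces~\cite{Surf}. There, too, failure of the
inequality is shown to force a differential equation. Inequalities of that
kind, applied to the curve $(f,f',\dots,f^{(k)})$, involve the canonical
class of the ambient space, which grows with $k$. The constant in
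(\ref{main}) does not.
\item Like the proofs in \cite{Os,St86}, ours rests on one auxiliary
differential polynomial. It is differentially homogeneous in the sense of
Schmidt~\cite{Sch}, and is found by counting dimensions, as jet
differentials have been since Green and Griffiths~\cite{GG}. The count works
because the typical number of parts of a partition carries a logarithmic
factor~\cite{EL}. The same logarithm, and the probabilistic point of view,
occur in Demailly's work~\cite{De}.
\end{itemize}

\section{The Auxiliary Polynomial}\label{S2}

Nevanlinna's proof uses $y_1=-y^2\tilde y_1$, which vanishes on every
constant. The next theorem provides a substitute for its powers $y_1^s$.

\begin{thm}\label{AUX} Let there be given $\epsilon>0$, finitely many
conditions, and finitely many non-zero prime differential ideals of
$\K\{y\}$ or $\K\{\tilde y\}$. Then there exist integers $s\ge1$ and
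$0\le d\le(2+\epsilon)s$, and non-zero $Q\in\K\{y\}$,
$\tilde Q\in\K\{\tilde y\}$ with $Q=y^d\tilde Q$, such that
\begin{itemize}
\item[(i)] for each given condition on $y$, of codimension $c$, the
(ordinary) ideal it generates in $\K\{y\}$ contains $D^iQ$ for
$0\le i<(c-1)s$;
\item[(ii)] each given prime ideal of $\K\{y\}$ contains all partial
derivatives $\partial^\mu Q$ of order $|\mu|<s$.
\end{itemize}
The same holds for $\tilde Q$ and the data referring to $\tilde y$.
\end{thm}

\proof Choose $0<\delta<1$ with $(2+\delta)/(1-\delta)\le2+\epsilon$. For a
large integer $n$ put
$$q=e^{-1/n},\qquad s=\lceil(1-\delta)n\log n\rceil,\qquad
Z=\prod_{j\ge1}(1-q^j)^{-1}.$$
All $O$-terms refer to $n\to\infty$. The {\it mean} of a sequence $a(W)$,
$W=0,1,\dots$, is $\langle a\rangle=(1-q)\sum_Wa(W)q^W$. If $a(W)$ counts
the members of weight $\le W$ in a set with non-negative weights, then
$\langle a\rangle\le\sum q^{\rm weight}$, with equality for integer weights.

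\smallskip{\it The unknowns.} In $\K\{u,v\}$ give $u_i$ and $v_i$ the weight
$i+1$. Let $V_W$ be the $\K$-span of the monomials of weight $\le W$ and
degree $\le(2+\delta)n\log n$. The numbers $q^{\rm weight}/Z^2$ form a
probability distribution on the set of all monomials. The expected degree is
$$2\sum_{j\ge1}\frac1{e^{j/n}-1}\le2n\log n+O(n).$$
By Markov's inequality we have, for $n$ large,
\begin{equation}\label{unknowns}
\langle\dim V_W\rangle\ge\tfrac14\delta Z^2 .
\end{equation}
We put $y=v/u$, so that
$\K\{u,v\}\subset\T=\K\{y\}[u_0^{\pm1},u_1,u_2,\dots]$. Each of the data
referring to $y$ will define a subspace of $V_W$ of mean codimension
$o(Z^2)$. For those referring to $\tilde y=u/v$, interchange $u$ and $v$.

\smallskip{\it Conditions.} Let $\q\subset\K\{y\}$ be generated by a
condition of codimension $c\ge2$ in $y_0,\dots,y_k$. We require of
$F\in V_W$ that
\begin{equation}\label{req1}
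D^iF\in\q\T\qquad(0\le i<(c-1)s).
\end{equation}
Let $H(W)$ be the dimension of the span in $\T/\q\T$ of the monomials of
weight $\le W$. The variables $u_i,v_i$ with $i\le k$ are mapped into a
finitely generated algebra of dimension at most $2k+2-c$. Hence the
monomials of weight $\le W$ in these variables span a space of dimension
$O((W+1)^{2k+2-c})$, and
$$\langle H\rangle=O\Big(n^{2k+2-c}\prod_{j>k+1}(1-q^j)^{-2}\Big)
=O(n^{-c}Z^2).$$
On the subspace where $F,\dots,D^{i-1}F\in\q\T$, the map
$F\mapsto D^iF \bmod\q\T$ is $\K$-linear, of rank at most $H(W+i)$. So the
mean codimension of (\ref{req1}) is at most
$$\langle H\rangle\sum_{i<(c-1)s}q^{-i}\le\langle H\rangle\,n\,e^{(c-1)s/n}
=O(n^{-(c-1)\delta}Z^2).$$

\smallskip{\it Prime ideals.} In a given prime ideal $\p$ choose $A\ne0$ of
least order $k$, and of least degree in $y_k$. Then $\hat A\notin\p$. Put
$x=1/\hat A$ and $A_j=D^jA\in\p$. We require that
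\begin{equation}\label{req2}
F\in\p^s\T[x].
\end{equation}
Since $A_j-\hat Ay_{k+j}$ has order less than $k+j$ for $j\ge1$, the algebra
$\K\{y\}[x,u_0,u_1,\dots]$ is generated by $y_0,\dots,y_k,x$, the $A_j$
$(j\ge1)$ and the $u_i$ $(i\ge0)$. We give these generators new weights:
$\tau$ to $y_0,\dots,y_k$ and $x$, $j-\frac12$ to $A_j$, and $i+\frac12$ to
$u_i$.

Both $Dy_k$ and $Dx$ are polynomials in $y_0,\dots,y_k,x,A_1$ of degree at
most one in $A_1$. If $0<\tau\le\frac12$ is small enough, $D$ therefore
raises the new weight by at most $1$. Since $u$ and $v=uy$ have new weight
$\le1$, every $F\in V_W$ is a combination of monomials in the generators of
new weight $\le W$. Those whose degree $\deg_A$ in the $A_j$ is at least $s$
lie in $\p^s\T[x]$. For every fixed integer $L\ge1$, the mean codimension of
(\ref{req2}) is thus at most
\begin{align*}
\sum_{\deg_A<s}q^{\rm weight}&\le q^{-Ls}\sum q^{{\rm weight}+L\deg_A}\\
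&=q^{-Ls}(1-q^\tau)^{-k-2}\prod_{j\ge1}(1-q^{j-\frac12})^{-1}
\prod_{j>L}(1-q^{j-\frac12})^{-1}\\
&=O\big(n^{(1-\delta)L}\cdot n^{k+2}\cdot nZ\cdot n^{1-L}Z\big)
=O(n^{k+4-\delta L}Z^2).
\end{align*}
We take $L>(k+4)/\delta$.

\smallskip{\it Elimination of $u$.} By (\ref{unknowns}), for $n$ large some
$V_W$ contains an element $F\ne0$ that satisfies all requirements. Put
$\eta_i=D^i(u_1/u_0)$ and $\tilde\eta_i=D^i(v_1/v_0)$. The monomials
$u^d\eta^\mu$ $(d\in\Z)$ form a basis of $\T$ over $\K\{y\}$. The
homogeneous part of $F$ of degree $d$ is
\begin{equation}\label{gauge}
u^d\sum_\mu Q_{d,\mu}\,\eta^\mu=v^d\sum_\mu\tilde Q_{d,\mu}\,\tilde\eta^\mu,
\qquad Q_{d,\mu}\in\K\{y\},\quad\tilde Q_{d,\mu}\in\K\{\tilde y\}.
\end{equation}
From (\ref{req1}), Leibniz' rule and induction on $i$, every $Q_{d,\mu}$
satisfies (i). From (\ref{req2}), it lies in $\p^s\K\{y\}[x]$. Its partial
derivatives of order $<s$ then lie in $\p\K\{y\}[x]\cap\K\{y\}=\p$, which is
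(ii). The same applies to $\tilde Q_{d,\mu}$.

Choose $d$ such that (\ref{gauge}) is not zero, and then $\mu$ of maximal
total degree with $Q_{d,\mu}\ne0$. The substitution
$\tilde\eta_i=\eta_i+D^i(y_1/y_0)$ is a translation, so it does not change
the terms of highest degree. Hence $Q_{d,\mu}=y^d\tilde Q_{d,\mu}$. Finally,
$d\le(2+\delta)n\log n\le(2+\epsilon)s$.\Ende

\section{Value Distribution}\label{S3}

We need two lemmas about a differential polynomial
$P\in\K\{y\}\setminus\K$, which may have singular solutions. The first deals
with contact of bounded order. It rests on the computation of the formal
index of a differential operator, see Malgrange~\cite{Mal}.

\begin{lem}\label{CONTACT} For $0\le a<j$ the set defined over
$\overline\K$ by
\begin{equation}\label{locus}
D^iP=0\ \ (i<j),\qquad D^i\hat P=0\ \ (i<a),\qquad D^a\hat P\ne0
\end{equation}
has codimension at least $j-a$.\end{lem}

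\proof A point $\xi$ of this set, continued arbitrarily to an infinite
sequence, defines the differential homomorphism
$G\mapsto\sum_i(D^iG)(\xi)t^i/i!$ from $\K\{y\}$ to $\overline\K[[t]]$. Let
$k$ be the order of $P$ and $a_i(t)$ the image of $\partial_iP$, so that
$\ord a_k=a$. The differential of $(P,DP,\dots,D^{j-1}P)$ at $\xi$ is the
map $w\mapsto Lw\bmod t^j$, where $L=\sum a_i(t)(d/dt)^i$.

With $\rho=\min_i(\ord a_i-i)$ we have $Lt^n=\chi(n)t^{n+\rho}+\cdots$. Here
$\chi$ is a non-zero polynomial of degree at most $k$, and $\rho\le a-k$. If
$\rho\ge0$, at most $\rho+k$ non-negative integers fail to be the order of
some $Lt^n$. The same is true if $\rho<0$, since then $0,\dots,-\rho-1$ are
roots of $\chi$. As $\rho+k\le a$, the differential has rank at least
$j-a$.\Ende

We saturate the ideal of the equations in (\ref{locus}) with respect to
$D^a\hat P$, and choose generators. This gives a condition $(P,a,j)$ of
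codimension $j-a$. Apart from the poles of finitely many elements of $\K$,
$f$ meets it wherever $f\ne\infty$, $\ord\hat P[f]=a$ and $\ord P[f]=j$.

The second lemma deals with proximity and with contact of high order. Let
$P^*$ run through the partial derivatives $\partial^\mu P\notin\K$,
$|\mu|\ge0$. By the Ritt--Raudenbush theorem~\cite{Ritt}, the radical of
$(P^*,DP^*,\dots)$ is a finite intersection of prime differential ideals. We
call all these the {\it primes of} $P$.

\begin{lem}\label{INT} Suppose that the primes of $P$ contain
$\partial^\mu Q$ for $|\mu|<s$. Let $\partial_iP\ne0$ and
$\Delta=P/\partial_iP$. Then $Q/\Delta^s$ is integral over the $\K$-algebra
generated by $y$, $\Delta$ and the logarithmic derivatives $DG/G$,
$0\ne G\in\K\{y\}$.\end{lem}

\proof Let $\O$ be a valuation ring of $\K\langle y\rangle$ containing this
algebra, with valuation $|\cdot|$ written multiplicatively. We have to show
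that $|Q|\le|\Delta|^s$. The valuation is trivial on $\K$, and
$|DG|\le|G|$ for every $G\in\K\langle y\rangle$. In particular,
$|y_j|\le1$ for all $j$.

Among the multi-indices $\mu$ for which $|\partial^\mu P||\Delta|^{|\mu|}$
is largest, let $\lambda$ have maximal order. Since $P=\Delta\partial_iP$,
we have $|\lambda|\ge1$. Write $\partial^\lambda P=\partial_lP^*$, where
$P^*$ is a partial derivative of order $|\lambda|-1$.

Take indeterminates $x_j$ with $Dx_j=x_{j+1}-(D\Delta/\Delta)x_j$. Then
$y_j\mapsto y_j+\Delta x_j$ defines a differential homomorphism on
$\K\{y\}$. By Taylor's formula and the choice of $\lambda$, the polynomial
$$R(x)=\frac{P^*(y_0+\Delta x_0,\,y_1+\Delta x_1,\dots)}
{\Delta\,\partial^\lambda P}$$
has coefficients in $\O$, and its reduction modulo the maximal ideal has
degree exactly one. Now $D$ preserves $\O$ and its maximal ideal. So if
$x_h$ is the last variable in the reduction of $R$, then the reduction of
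$D^jR$ has degree one and last variable $x_{h+j}$.

Extend the valuation to an algebraic closure. By Hensel's lemma, for every
$n$ the system $R=DR=\dots=D^nR=0$ has a solution there with $|x_j|\le1$.
The point $\xi=(y_j+\Delta x_j)_j$ is then a common zero of
$P^*,\dots,D^nP^*$. For $n$ large, the radical of the ideal of these
polynomials contains every $\partial^\mu Q$ with $|\mu|<s$. Thus the Taylor
expansion of $Q$ about $\xi$ has no terms of order $<s$. Since
$|\xi_j|\le1$ and $|y_j-\xi_j|\le|\Delta|$, we obtain
$|Q|\le|\Delta|^s$.\Ende

\begin{thm}\label{SMT}{\sc [Second Main Theorem]} For any targets and any
$\epsilon>0$ there exists a non-zero $\Omega\in\K\{y\}$, such that every
admissible $f$ with $\Omega[f]\not\equiv0$ satisfies
$$m(r,\phi)+N(r,\kappa)\le(2+\epsilon)T(r,f)+S(r,f).$$
\end{thm}

\proof We write $E$ for functions $\ge1$ with $m(r,E)=S(r,f)$, and $\sigma$
for non-negative weights with $N(r,\sigma)=S(r,f)$. They may change from
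line to line.

\smallskip{\it Passage to $1/f$.} Write each $P\in\P$ as
$\tilde y^{-\gamma}\tilde P$ with $\tilde P\in\K\{\tilde y\}$. Let
$\tilde\P$ consist of $\tilde y$ and those $\tilde P$ which are not in $\K$.
With $\tilde\partial_l=\partial/\partial\tilde y_l$, the chain rule gives
\begin{equation}\label{chart}
y^2\,\frac{\partial_iP}P=-\sum_{l\ge i}\binom li
\frac{D^{l-i}(\tilde y^2)}{\tilde y^2}
\Big(\frac{\tilde\partial_l\tilde P}{\tilde P}
-\gamma\frac{\tilde\partial_l\tilde y}{\tilde y}\Big).
\end{equation}
Where $|f|\le1$, let $\psi$ be the maximum of $1$ and all
$|\partial_iP[f]/P[f]|$, $P\in\P$. Where $|f|>1$, define $\psi$ in the same
way with $\tilde\P$ and $1/f$. By (\ref{chart}) and the lemma on the
logarithmic derivative, $\phi\le E\psi$. Taking for $i$ the order of $P$ we
also see that at a pole of $f$, $\nu(z)$ is at most the largest of the
orders $\ord_z(R/\hat R)[1/f]$, $R\in\tilde\P$.

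Let $b(z)$ be the maximum of $0$ and the orders $\ord_zP[f]$, $P\in\P$. At
the poles of $f$ use $\tilde\P$ and $1/f$ instead. Then
\begin{equation}\label{bbound}
N(r,b)\le C\,T(r,f)+S(r,f),
\end{equation}
where $C$ depends only on $\P$.

\smallskip{\it The estimates.} Fix an integer $J\ge1$. We apply
Theorem~\ref{AUX}, with $\epsilon/2$, to the given conditions, the
conditions $(P,a,j)$ with $a<j\le J$, and the primes of $P$, where $P$ runs
through $\P$ and $\tilde\P$. This yields $Q$, $\tilde Q$, $d$ and $s$.
Lemma~\ref{INT} then yields finitely many equations of integral dependence,
which involve finitely many $DG/G$.

Let $\Omega_J$ be the product of $Q$, these $G$, the members of $\P$ and
$\tilde\P$ and their non-zero first partial derivatives, multiplied by a
power of $y$ so as to lie in $\K\{y\}$. Suppose $\Omega_J[f]\not\equiv0$.
Then $f$ may be substituted in the equations. Put
$\omega(z)=\ord_zQ[f]+d\,p(z)$; at a pole of $f$ this is
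$\ord_z\tilde Q[1/f]$. Jensen's formula reads
\begin{equation}\label{jensen}
N(r,\omega)+\frac1{2\pi}\int_0^{2\pi}
\log\frac{\max\{1,|f|\}^d}{|Q[f]|}(re^{i\theta})\,d\theta=d\,T(r,f)+O(1).
\end{equation}
We claim that
\begin{align}
|Q[f]|&\le E\,\psi^{-s}\max\{1,|f|\}^d,\label{e1}\\
\omega(z)&\ge s\,(\max\{1,c(z)\}-1)-\sigma(z),\label{e2}\\
\omega(z)&\ge s\,(\nu(z)-1)-\sigma(z)\qquad\hbox{if }b(z)\le J,\label{e3}\\
\omega(z)&\ge s\,\nu(z)-C_J-\sigma(z),\label{e4}
\end{align}
with $C_J$ independent of $f$. By symmetry it is enough to consider points
where $|f|\le1$ in (\ref{e1}), and points where $f\ne\infty$ in the others.

If $\psi=1$, (\ref{e1}) follows from the lemma on the logarithmic
derivative. Otherwise $1/\psi=|\Delta[f]|<1$ for one of the quotients
$\Delta=P/\partial_iP$. The coefficients of the monic equation for
$Q[f]/\Delta[f]^s$ are then bounded by some $E$, and hence so are its roots.

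The inequalities (\ref{e2}) and (\ref{e3}) follow from
Theorem~\ref{AUX}(i), applied to the given conditions and to the conditions
$(P,a,j)$, respectively. The poles of the finitely many elements of $\K$
involved are accounted for by $\sigma$.

In (\ref{e4}) we may assume that $\nu(z)=\ord_z\Delta[f]>0$, where
$\Delta=P/\hat P$. Logarithmic derivatives have only simple poles. So the
coefficients of the equation for $Q[f]/\Delta[f]^s$ have poles of order at
most $C_J+\sigma(z)$ at $z$, and the same follows for its roots.

We insert (\ref{e1})--(\ref{e4}) into (\ref{jensen}) and divide by $s$. For
any $J'>J$ we use (\ref{e2}) and (\ref{e3}) where $b\le J$, only (\ref{e2})
and $\nu\le b+\sigma$ where $J<b\le J'$, and (\ref{e2}) and (\ref{e4}) where
$b>J'$. The result is
\begin{multline}\label{band}
m(r,\phi)+N(r,\kappa)\le\big(2+\tfrac\epsilon2\big)T(r,f)\\
+N(r,b\,{\bf 1}_{J<b\le J'})+\frac{C_J}{J'}N(r,b)+S(r,f).
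\end{multline}

\smallskip{\it Averaging.} Fix an integer $t\ge4C/\epsilon$, and choose
$1=J_0<J_1<\dots<J_t$ successively with $J_{i+1}\ge tC_{J_i}$. Put
$\Omega=\Omega_{J_0}\cdots\Omega_{J_{t-1}}$, and take the mean of
(\ref{band}) over the pairs $(J,J')=(J_i,J_{i+1})$. The ranges
$J_i<b\le J_{i+1}$ are disjoint. So the two terms containing $b$ contribute
at most $2N(r,b)/t$, and (\ref{bbound}) completes the proof.\Ende

\section{Zeros Of Differential Polynomials}\label{S4}

In this section $f$ is admissible and satisfies no algebraic differential
equation over $\K$. As before, for given targets and $\epsilon$ it is enough
to exclude one equation. We write $F=\max\{1,|f|\}$.

\begin{cor}\label{COR1} Let $P=y_k+R(y_0,\dots,y_{k-1})$, where $R$ is any
polynomial over $\K$, and let $a_1,\dots,a_q\in\K$ be distinct. Then, up to
a term $\epsilon T(r,f)+S(r,f)$ on the right hand side,
\begin{align}
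q\,T(r,P[f])&\le T(r,f)+\Nb(r,f)
+\sum_{j=1}^q\Nb\Big(r,\frac1{P[f]-a_j}\Big),\label{hay}\\
N(r,P[f])&\le N(r,f)+\Nb(r,f)+\Nb\Big(r,\frac1{P[f]}\Big).\label{gol}
\end{align}
\end{cor}

\proof Take $\P=\{y,P-a_1,\dots,P-a_q\}$. All separants equal $1$, so that
$\phi\ge F$ and $\phi\ge F^2/|P[f]-a_j|$. Moreover,
$$\kappa(z)\ge(p(z)-1)^++\max_j\big(\ord_z(P[f]-a_j)-1\big)^+ .$$
The differences $a_i-a_j$ are non-zero small functions, so maxima over $j$
may be replaced by sums at the cost of $S(r,f)$. By the First Main Theorem,
the left hand side of (\ref{main}) is therefore at least
$$T(r,f)-\Nb(r,f)+\sum_j\Big(T(r,P[f])-\Nb\Big(r,\frac1{P[f]-a_j}\Big)\Big)
-S(r,f).$$
This gives (\ref{hay}). For (\ref{gol}) take $q=1$ and $a_1=0$, and use
instead
$$m(r,\phi)\ge2m(r,f)+N(r,P[f])-N(r,1/P[f])-O(1),$$
which follows from $\phi\ge F^2/|P[f]|$ and Jensen's formula.\Ende

\noindent{\sc Examples.} For $P=y_k$, (\ref{gol}) is Gol'dberg's inequality,
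with the zeros of $f^{(k)}$ counted only once. For $n\ge k+2$ and $a\in\K$,
the function $f^{(k)}+f^n-a$ has characteristic $nT(r,f)+S(r,f)$. By
(\ref{hay}), the counting function of its distinct zeros is at least
$(n-2-\epsilon)T(r,f)-S(r,f)$.

\medskip The equation need not be solved for its highest derivative. The
next result applies, for example, to $y_0^n+y_1^n+\dots+y_k^n-1$.

\begin{cor}\label{COR2} Let $P\in\C[y_0,\dots,y_k]$ have degree $n\ge2$.
Suppose that $P$ and its gradient have no common zero, and that the gradient
of the leading form of $P$ vanishes only at the origin. If $f$ is entire,
then
$$N(r,1/P[f])\ge(n-1-\epsilon)T(r,f)-S(r,f).$$
\end{cor}

\proof Outside some ball in $\C^{k+1}$ we have
$\max_i|\partial_iP|\ge const\cdot\|y\|^{n-1}$. Inside it,
$|P|+\max_i|\partial_iP|$ has a positive lower bound. With $\P=\{P\}$ this
gives $\log^+\phi\ge(n+1)\log F-\log|P[f]|-O(1)$. Now integrate and apply
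Theorem~\ref{SMT}.\Ende

\section{Laurent Expansions}\label{S5}

The Painlev\'e test derives relations between Laurent coefficients from a
differential equation. Theorem~\ref{SMT} allows us to argue in the opposite
direction. At a pole $z_0$ of order $p$ we write
$$f(z)=(z-z_0)^{-p}\big(a_0+a_1(z-z_0)+a_2(z-z_0)^2+\cdots\big).$$

\begin{thm}\label{LAU} Let a system of polynomial equations for
$a_0,\dots,a_{\ell-1}$, with coefficients in $\K$, define a set of
codimension $c\ge p+2$. Let $f$ be admissible, with $m(r,f)=S(r,f)$. Suppose
that every pole $z_0$ of $f$ has order $p$, and that the system, evaluated
at $z_0$, holds whenever its coefficients are finite there. Then $f$ solves
an algebraic differential equation over $\K$, which depends only on $p$ and
the system.\end{thm}

\proof Inversion of power series is an isomorphism between the set of
vectors $(a_0,\dots,a_{\ell-1})$ with $a_0\ne0$ and the set of vectors
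$(\tilde y_p,\dots,\tilde y_{p+\ell-1})$ with $\tilde y_p\ne0$. We transfer
the system, saturate with respect to $\tilde y_p$, and add the equations
$\tilde y_0=\dots=\tilde y_{p-1}=0$. This gives a condition of codimension
$p+c$. Hence
$$N(r,\kappa)\ge(p+c-1)\Nb(r,f)-S(r,f)\ge(2+1/p)\,T(r,f)-S(r,f).$$
By Theorem~\ref{SMT} with $\epsilon<1/p$ we have $\Omega[f]\equiv0$.\Ende

\noindent{\sc Example.} At simple poles three relations suffice, but two do
not. Let $w_1,w_2$ be independent solutions of $w''+Aw=0$ with $A=1/\Gamma$,
and put $g=w_1/w_2$. Then $2A$ is the Schwarzian derivative of $g$, so that
$T(r,A)=S(r,g)$. For almost every $a\in\C$ the solution $w=w_1-aw_2$
satisfies $N(r,1/w)\sim T(r,g)$. The function $f=w'/w$ has $a_0=1$ and
$a_1=0$ at every pole. From $f'+f^2=-A$ we obtain $m(r,f)=S(r,f)$. By
H\"older's theorem on $\Gamma$, the same identity shows that $f$ solves no
algebraic differential equation over $\C(z)$.

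\section{The Yosida Classes}\label{S6}

Following Steinmetz~\cite{StY}, a transcendental meromorphic function $f$
belongs to $\Y_{\alpha,\beta}$ ($\alpha$ real, $\beta>-1$) if the functions
$f_h(z)=h^{-\alpha}f(h+h^{-\beta}z)$, $|h|\ge1$, form a normal family
without constant limits as $h\to\infty$. We allow all determinations of the
powers. By Theorems 8, 10 and 11 of \cite{StY}, $m(r,f)=O(\log r)$, and
every limit function $\f$ belongs to $\Y_{0,0}$ and satisfies
\begin{equation}\label{yos}
m(r,\f)=O(\log r),\qquad n(r,\f)\asymp T(r,\f)\asymp r^2 .
\end{equation}
In particular, Theorem~\ref{LAU} with $\K=\C(z)$ is available in every class
$\Y_{\alpha,\beta}$.

The limit functions of $f$ form a compact set. It is invariant under
translations, since $f_{h_n}\to\f$ implies $f_{h_n'}\to\f(z_0+\cdot)$ for
$h_n'=h_n+h_n^{-\beta}z_0$. It therefore contains minimal non-empty closed
invariant sets, whose members we call {\it recurrent}.

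\begin{thm}\label{YOS} Let $f\in\Y_{\alpha,\beta}$, and let
$\Sigma\subset\C^\ell$ be an algebraic set of dimension $e$ and codimension
$c=\ell-e\ge p+2$. Suppose that every pole of every limit function has order
$p$, with $(a_0,\dots,a_{\ell-1})\in\Sigma$. Then
\begin{itemize}
\item[(i)] all limit functions solve one autonomous algebraic differential
equation;
\item[(ii)] every recurrent limit function solves such an equation of order
$$k\le(e+1)\,\frac{c+p-1}{c-p-1}.$$
\end{itemize}
In particular, $k\le e+1$ if $c>(2e+3)p+1$.\end{thm}

\noindent{\sc Remarks.}
\begin{itemize}
\item The hypothesis is only asymptotic. It holds if the poles $h$ of $f$
have order $p$, have distance at least $const\cdot|h|^{-\beta}$ from the
other poles, and the Laurent vectors of the functions $f_h$ at the origin
accumulate only on $\Sigma$.
\item The bound does not involve the degree of $\Sigma$. For instance, if
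$p=1$ and $\Sigma\subset\C^5$ is any finite set, then $k=1$. The recurrent
limit functions are then elliptic, by the theorem of Briot and Bouquet and
(\ref{yos}).
\item For $e=1$ the order $e+1$ does occur. Take the quotient
$\exp(az)\,\sigma(z-b)/\sigma(z)$ of Weierstrass sigma functions, with
multipliers of modulus one that are not both roots of unity.
\end{itemize}

\proof Part (i) follows from (\ref{yos}) and Theorem~\ref{LAU} with
$\K=\C$.

For (ii) let $M$ be a minimal set. The solutions in $M$ of an autonomous
equation form a closed invariant subset. So all $g\in M$ annihilate the same
prime differential ideal $\p\subset\C\{y\}$, and $\p\ne0$ by (i). Choose
$A\in\p\setminus\{0\}$ of least order $k\ge1$, and of least degree in $y_k$.
Then $\hat A\notin\p$. Put $H=-\partial_{k-1}A/\hat A$. We call the poles of
$g$ and the zeros of $\hat A[g]$ the {\it special points} of $g$. They
include the poles of $H[g]$.

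By compactness and Hurwitz' theorem (applied to $1/g$ near poles), the
number of special points in a disc of radius $1$ is bounded on $M$. For the
same reasons, those $g\in M$ without special points in $|z|<\delta$ form a
compact set, on which $H[g](0)$ is continuous. Thus $H[g]$ is bounded
outside the discs of radius $\delta$ about the special points. For $\delta$
small, the components of the union of these discs have diameter less than
$1$. Let $U_r$ be the union of the disc $|z|<r$ and the components meeting
it. Its boundary has length $O(r)$, so the residues of $H[g]$ in $U_r$ have
sum $O(r)$.

On the other hand, $U_r$ contains $\asymp r^2$ poles of $g$. By
Lemma~\ref{RES} below this is possible only if $(k-e-1)(p+c-1)\le2kp$, which
is (ii).\Ende

It remains to compute the residues. For $k=1$ they just count critical
points and poles. In general they are orders of Wronskians, as in
Pl\"ucker's formula. The second step of the proof is an analogue of
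Yamanoi's estimate~\cite{Y04b} for subvarieties of codimension two.

\begin{lem}\label{RES} For some $g\in M$, the residue of $H[g]$ is at least
$(k-e-1)(p+c-1)-2kp$ at every pole of $g$, and non-negative at every other
point.\end{lem}

\proof Let $\mu$ be a translation invariant probability measure on $M$, and
$X$ the set of those $g\in M$ for which $0$ is special. For Borel sets
$B\subset X$ let $\pi(B)$ be the $\mu$-average number of points $z$ in the
unit square with $g(z+\cdot)\in B$. This is a finite measure. If
$\pi(B)=0$, then $\mu$-almost no $g$ has a translate in $B$. If $\pi(B)>0$,
then by Fatou's lemma there is some $g$ for which
$\{z:g(z+\cdot)\in B\}$ has positive upper density. It suffices to prove the
assertion at $z=0$ for $\pi$-almost every $g\in X$.

\smallskip{\it Generic series.} For $g\in X$ let $\gamma_g=\sum\gamma_jt^j$
be the Taylor series of $g$ at $0$. If $0$ is a pole we take that of $1/g$
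instead, and in the first two steps replace $A$ by its numerator in
$\C\{\tilde y\}$.

We use a classical normal form (Hurwitz~\cite{Hu}; see also \cite{Mah}).
Define $\rho$ and $\chi$ as in Lemma~\ref{CONTACT}, for the operator with
coefficients $\partial_iA[\gamma_g]$. Let $n$ be the least integer exceeding
$k$, $\rho+2k$ and all integer roots of $\chi$. Substitute
$\gamma_g=\sum_{j\le n}\gamma_jt^j+t^nw$, where $w=\sum_{j\ge1}w_jt^j$, into
$A=0$, and divide by $t^{n+\rho}$. The non-linear terms in $w$ carry the
factor $t^{2n-2k}$ before division. With $\vartheta=t\,d/dt$ we obtain
\begin{equation}\label{normal}
\chi(n+\vartheta)w=t\,\Phi(t,w,\vartheta w,\dots,\vartheta^kw).
\end{equation}
The coefficients of the polynomials $\chi$ and $\Phi$ are polynomials in
$\gamma_0,\dots,\gamma_n$ which depend only on $A$, $n$ and $\rho$. Thus all
$w_j$ are rational functions of $\gamma_0,\dots,\gamma_n$.

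We divide $X$ into countably many Borel sets, according to $n$, $\rho$, and
whether $0$ is a pole. On each of them consider the distribution of
$(\gamma_0,\dots,\gamma_n)$ under $\pi$. We split off its atoms, then the
irreducible curves that still have positive mass, and so on. Up to a null
set, $X$ becomes a countable union of sets $B$ with $\pi(B)>0$ and the
following property: on $B$ the vector $(\gamma_0,\dots,\gamma_n)$ lies in an
irreducible variety $V$, and it lies in any given proper subvariety only for
a null set of $g$.

Fix $B$ and let $F=\C(V)$. Equation (\ref{normal}) defines a series
$\gamma\in F[[t]]$ which solves $A=0$ and specialises to $\gamma_g$ for all
$g\in B$. Any given non-zero element of $F$ is finite and non-zero for
almost every $g\in B$.

\smallskip{\it The variety $V$ has dimension $k-1$.} The field generated by
$g\in M$ and its derivatives has transcendence degree $k$, and the relations
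among them do not depend on $g$. So $V$ lies in an irreducible variety of
dimension $k$. On it $\hat A$ (or $\tilde y$, in the case of a pole) does
not vanish identically, while it vanishes on $V$. Hence $\dim V\le k-1$.

Suppose that $\dim V\le k-2$. By induction from (\ref{normal}), $w_j$ is a
linear combination of fractions of the following kind. The numerator is a
product of at most $j$ coefficients of $\Phi$, and the denominator is a
product in which each $\chi(n+i)$, $i\ge1$, occurs at most $j/i$ times. The
polynomial $\prod_{i\le s}\chi(n+i)^{\lfloor s/i\rfloor}$ has degree
$O(s\log s)$. If $G\in\C[y_0,\dots,y_{k-1}]$ has degree at most $d$, it is a
common denominator for the first $s$ coefficients of $G[\gamma]$, and the
numerators have degree $O(d+s\log s)$.

Fix any integer $\lambda\ge1$ and let $s=\lambda d$. Then $G[\gamma]=O(t^s)$
amounts to $O(d(d\log d)^{k-2})$ linear equations for more than $d^k/k!$
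unknowns. For $d$ large there is a solution $G\ne0$. Take $g$ such that
$\{z:g(z+\cdot)\in B\}$ has positive upper density. The function $G[g]$ (or
$G[1/g]$) is not identically zero, since $k$ is minimal. It has a zero of
order at least $\lambda d$ at each point of this set, while its
characteristic is at most $kd\,T(r,g)+O(\log r)$. For $\lambda$ large this
contradicts $T(r,g)=O(r^2)$.

\smallskip{\it The Wronskian.} Let $\delta_1,\dots,\delta_{k-1}$ be a basis
of the derivations of $F$ over $\C$, acting on the coefficients of power
series. Since $A$ is autonomous, the series
$\gamma',\delta_1\gamma,\dots,\delta_{k-1}\gamma$ solve the linearised
equation.

They are linearly independent over $F$. For suppose that $a\,d/dt+\delta$
annihilates $\gamma$, where $a\in F$ and $\delta$ is a derivation of $F$.
Then it annihilates a non-zero series of positive order, namely
$\hat A[\gamma]$ or $\gamma$ itself. The lowest term shows that $a=0$. Then
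$\delta=0$, since the $\gamma_j$ generate $F$.

Let $W\ne0$ be the Wronskian of these $k$ series. If $0$ is not a pole,
Abel's formula gives $H[\gamma]=W'/W$, with residue $\ord W\ge0$. If $0$ is
a pole, multiplication by $\gamma^{-2}$ turns our series into solutions of
the original equation linearised at $1/\gamma$. So $H[1/\gamma]$ has residue
$\ord W-2kp$.

In the latter case $\gamma_0,\dots,\gamma_{p+\ell-1}$ generate a field of
transcendence degree at most $e$. At least $k-e-1$ independent derivations
vanish on it. The solution space thus has a basis with orders
$o_1<\dots<o_k$, at least $k-e-1$ of which are $\ge p+\ell$. Consequently
$$\ord W=\sum_{i=1}^k(o_i-i+1)\ge(k-e-1)(p+\ell-e-1)=(k-e-1)(p+c-1).$$
For almost every $g\in B$ the Laurent expansion of $H[g]$ at $0$ is obtained
by specialisation, and has the same residue.\Ende

\begin{thebibliography}{99}
\bibitem{De} J.-P. Demailly, Holomorphic Morse inequalities and the
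Green--Griffiths--Lang conjecture, Pure Appl. Math. Q. 7 (2011), 1165--1207.
\bibitem{EL} P. Erd\H{o}s and J. Lehner, The distribution of the number of
summands in the partitions of a positive integer, Duke Math. J. 8 (1941),
335--345.
\bibitem{GG} M. Green and P. Griffiths, Two applications of algebraic
geometry to entire holomorphic mappings, The Chern Symposium 1979, Springer
1980, 41--74.
\bibitem{H59} W. K. Hayman, Picard values of meromorphic functions and their
derivatives, Ann. of Math. 70 (1959), 9--42.
\bibitem{H64} W. K. Hayman, Meromorphic Functions, Clarendon Press 1964.
\bibitem{HW} J. Huang and Y. Wang, A note on Hayman's problem, Canad. Math.
Bull. (2025).
\bibitem{Hu} A. Hurwitz, Sur le d\'eveloppement des fonctions satisfaisant
\`a une \'equation diff\'erentielle alg\'ebrique, Ann. Sci. \'Ecole Norm.
Sup. (3) 6 (1889), 327--332.
\bibitem{Mah} K. Mahler, Lectures on Transcendental Numbers, Lecture Notes
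in Math. 546, Springer 1976.
\bibitem{Mal} B. Malgrange, Sur les points singuliers des \'equations
diff\'erentielles, Enseign. Math. 20 (1974), 147--176.
\bibitem{Os} C. F. Osgood, Sometimes effective
Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better, J. Number Theory
21 (1985), 347--389.
\bibitem{Ritt} J. F. Ritt, Differential Algebra, Amer. Math. Soc. 1950.
\bibitem{Sch} W. M. Schmidt, Contributions to Diophantine approximation in
fields of series, Monatsh. Math. 87 (1979), 145--165.
\bibitem{St81} N. Steinmetz, \"Uber die Nullstellen von
Differentialpolynomen, Math. Z. 176 (1981), 255--264.
\bibitem{St86} N. Steinmetz, Eine Verallgemeinerung des zweiten
Nevanlinnaschen Hauptsatzes, J. Reine Angew. Math. 368 (1986), 134--141.
\bibitem{StY} N. Steinmetz, The Yosida class is universal, J. Anal. Math.
117 (2012), 347--364. Theorem numbers refer to the arXiv version of 2011.
\bibitem{Ts} M. Tsukamoto, Mean dimension of the dynamical system of Brody
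curves, Invent. Math. 211 (2018), 935--968.
\bibitem{Y04} K. Yamanoi, The second main theorem for small functions and
related problems, Acta Math. 192 (2004), 225--294.
\bibitem{Y04b} K. Yamanoi, Holomorphic curves in abelian varieties and
intersections with higher codimensional subvarieties, Forum Math. 16 (2004),
749--788.
\bibitem{Y13} K. Yamanoi, Zeros of higher derivatives of meromorphic
functions in the complex plane, Proc. London Math. Soc. 106 (2013),
703--780.
\bibitem{Surf} A sharp second main theorem for entire curves on surfaces,
preprint, arXiv:2612.40979.
\end{thebibliography}
\end{document}
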